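\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}

\title{Semialgebraic Dissections and the Period Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Hilbert's third problem for semialgebraic sets with algebraic coefficients, where the pieces may be moved by semialgebraic volume-preserving maps. We show that a complete invariant in $\R^n$ is the volume regarded as a formal integral in $n-1$ variables, subject to additivity, change of variables and Cauchy's theorem. The proof uses a homotopy operator which differentiates but never integrates. In the second part of the paper we show that the geometric form of the period conjecture is equivalent to the original conjecture of Kontsevich and Zagier. We also prove, unconditionally, that two plane regions of equal area can always be dissected into each other, and that the same holds for two solids of equal volume bounded by quadrics.
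\end{abstract}

\section{Introduction}

Kontsevich and Zagier conjectured that every equality between integrals of algebraic functions follows from additivity, change of variables and Stokes' formula~\cite{KZ}. These integrals are differences of volumes, and Cresson and Viu-Sos~\cite{CV} therefore proposed a geometric version, modelled on Hilbert's third problem. Given two semialgebraic sets of equal volume, can the first be cut into finitely many pieces and reassembled into the second by algebraic volume-preserving maps? The question may be asked in a fixed dimension, or after multiplying both sets by a unit cube. The difficulty is that the usual constructions of volume-preserving maps involve integration, and the integral of an algebraic function is seldom algebraic.

Our way of avoiding integration has a parallel in Saunders' work on Lepage equivalents~\cite{Sau}. He replaces a fibre integral by homotopy operators for the horizontal differential of the variational bicomplex. These are differential operators, and he applies them repeatedly, each step moving the remaining defect further along a finite filtration until the series stops. A procedure of that kind takes semialgebraic data to semialgebraic data. In the first part of this paper we use one to turn any instance of Cauchy's theorem in degree $n-1$ into a dissection of subsets of $\R^n$. This gives a complete invariant for the dissection problem in every dimension (Theorem~\ref{Tmain}).

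In the second part we draw two conclusions. The version of the problem which allows unit cubes is equivalent to the Kontsevich--Zagier conjecture (Theorem~\ref{Tstable}). The version in a fixed dimension has a positive answer in the plane (Theorem~\ref{Tplane}), and for solids bounded by quadrics (Theorem~\ref{Tquadric}). For arbitrary sets in dimension three or more we do not decide whether volume alone is a complete invariant; we show that this is equivalent to a form of the period conjecture in one dimension fewer.

\section{Notation}

We let $\A$ be the field of real algebraic numbers. All semialgebraic sets, maps and forms are defined over $\A$, and a Nash map is one which is semialgebraic and analytic. Throughout, $n=d+1\ge2$ and $I=(0,1)$, and points of $\R^n$ are written $(t,x)$ with $x\in\R^d$.

A semialgebraic set is \emph{negligible} if it has measure zero, and is a \emph{body} if it has finite volume. Bodies $A,B\subset\R^n$ are \emph{equivalent}, written $A\sim B$, if after the removal of negligible sets they are open and are related by a semialgebraic diffeomorphism with Jacobian $\pm1$. Such a map is Nash away from a negligible set, so this describes a finite dissection whose pieces are moved by volume-preserving Nash maps. We let $K_n$ be the abelian group generated by classes $[A]$ of bodies, with $[A]=[B]$ when $A\sim B$, and $[A\cup B]=[A]+[B]$ when $A$ and $B$ are disjoint.

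We use the elementary theory of semialgebraic sets~\cite{BCR}, in particular cylindrical decomposition. A semialgebraic map $g$ between spaces of the same dimension has an \emph{adapted partition}. This is a finite family of disjoint open sets $U_i$, filling the domain up to a negligible set, on each of which $g$ is smooth, its Jacobian has a constant sign $\varepsilon_i\in\{0,\pm1\}$, and $g$ is injective if $\varepsilon_i\ne0$. One consequence is that a bounded semialgebraic map has an integrable Jacobian.

Simplices are closed and have algebraic vertices. A map or form on a simplex is of class $C^p$ if it has a semialgebraic $C^p$ extension to a neighbourhood. We shall need Paw{\l}ucki's triangulation theorem~\cite{Paw}, in the following form. Let $W$ be a compact semialgebraic set, $f$ a continuous semialgebraic map on $W$, and $p\ge1$. Then there is a semialgebraic triangulation $h\colon|T|\to W$, compatible with any given finite family of semialgebraic subsets, such that $h$ and $f\circ h$ are of class $C^p$ and $h$ is a $C^p$ embedding on each open simplex. We also use the fact that continuous semialgebraic singular simplices compute the ordinary homology of a semialgebraic set~\cite{DK,EW}.

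\section{Background}

A \emph{symbol} in $d$ variables is a pair $[D,\rho]$, where $D\subset\R^d$ is semialgebraic and $\rho$ is a semialgebraic function, absolutely integrable on $D$. Its \emph{value} is $\int_D\rho$. The first two rules of Kontsevich and Zagier are these.
\begin{itemize}
\item[(R1)] $[D,\rho]$ is additive in $\rho$ and under disjoint unions in $D$, and is zero if $D$ is negligible.
\item[(R2)] $[\varphi(D),\rho]=[D,(\rho\circ\varphi)\,|\det D\varphi|]$ if $\varphi$ is a semialgebraic diffeomorphism between open sets.
\end{itemize}
We let $\F_d$ be the abelian group generated by the symbols in $d$ variables, subject to these rules. A $d$-form $\eta$ on an oriented $d$-simplex $\tau$ defines an element $[\tau,\eta]\in\F_d$, independent of the choice of affine coordinates by (R2), and we extend this notation additively to chains. The third rule changes the number of variables.
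\begin{itemize}
\item[(R3)] Let $C=\{(t,x):x\in D,\ a(x)<t<b(x)\}$, where $a$ and $b$ may be infinite. Let $F$ be semialgebraic on $C$ and continuous in $t$, with $\p_tF$ integrable, and let $F_a$, $F_b$ be its limits at the ends of each fibre. Then $[C,\p_tF]=[D,F_b-F_a]$.
\end{itemize}
Stokes' formula follows from these rules, as we shall check in Section~\ref{Sflat}. The \emph{Kontsevich--Zagier conjecture} says that a combination of symbols with value zero can be reduced to zero by (R1)--(R3).

There is one case of Stokes' formula in $d+1$ variables whose conclusion involves only symbols in $d$ variables, namely Cauchy's theorem.
\begin{itemize}
\item[(C)] $[\p\Delta,\eta]=0$ if $\Delta$ is an oriented $(d+1)$-simplex and $\eta$ is a closed $d$-form of class $C^d$ on $\Delta$.
\end{itemize}
We let $\Pc_d$ be the quotient of $\F_d$ by this rule.

When the pieces are polyhedra and are moved by isometries, volume is a complete invariant in the plane, whereas in space it must be supplemented by Dehn's invariant; see~\cite{Sah}. For piecewise linear maps the volume of a polytope is sufficient~\cite{HP}, and for smooth maps there is Moser's theorem~\cite{Mos}. In the semialgebraic case, Viu-Sos~\cite{Viu} showed that the rules convert any real period, up to sign, into the volume of a compact set. The two dissection problems were then formulated in~\cite{CV}. In a complementary direction, Ayoub~\cite{Ayo} gave a form of the period conjecture which uses Stokes' formula and no change of variables.

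The closest earlier result to ours is the theorem of Huber and W\"ustholz~\cite{HW}, that the linear relations between periods of curves are all induced by bilinearity and functoriality. That theorem concerns homology and cohomology classes, and does not itself provide a map between two regions. I know of no earlier solution of the dissection problem for general semialgebraic sets in any dimension greater than one.

\section{Bodies and integrals}

We start with the evident constructions in each direction. For a symbol $[D,\rho]$ put
\[
\mu[D,\rho]=\bigl[\{x\in D,\ 0<t<\rho(x)\}\bigr]-\bigl[\{x\in D,\ \rho(x)<t<0\}\bigr]\in K_n .
\]
This is additive in $D$. It is additive in nonnegative integrands, by the shear $(t,x)\mapsto(t+\rho_1(x),x)$. The general case follows by cutting $D$ according to the signs of $\rho_1$, $\rho_2$ and $\rho_1+\rho_2$. It respects (R2), by the map $(t,x)\mapsto(t/|\det D\varphi|,\varphi(x))$. We therefore have a homomorphism $\mu\colon\F_d\to K_n$.

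For a body $A$, let $\ell_A(x)$ be the length of its fibre over $x$. This is semialgebraic and integrable, and we put $\lambda(A)=[\R^d,\ell_A]\in\F_d$. Stacking the cells of a cylindrical decomposition by shears gives $A\sim\{0<t<\ell_A(x)\}$, so that
\begin{equation}\label{Eml}
\mu\lambda(A)=[A].
\end{equation}
Conversely, applying $\lambda$ to the two bodies which define $\mu[D,\rho]$, and subtracting, returns $[D,\rho]$.

We may always work with bounded sets, by a standard use of resolution of singularities~\cite{BB,Viu}. Given a symbol, cut its domain so that $\rho$ is Nash and nonzero on a connected open set. Let $V$ be the projective closure of the graph of $\rho$, with the rational form $\alpha=\rho\,\dd x^1\wedge\dots\wedge\dd x^d$. Resolve $V$ over $\A$ so that the exceptional locus, the zeros and poles of $\alpha$, and the preimage of the frontier of the graph all lie in a simple normal crossing divisor. Away from the divisor, the graph lifts to a union of connected components of the real locus.

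Cover the compact closure of this lift by finitely many coordinate boxes, in each of which $\alpha$ is a unit times a Laurent monomial and the lift contains an orthant. Integrability forces the exponents to be nonnegative. Thus cutting and changing variables makes both the domain and the integrand bounded. Applying this to $\ell_A$ shows that
\begin{equation}\label{Ebdd}
\text{every body $A$ is equivalent to a bounded body $A_0$ with $\lambda(A_0)=\lambda(A)$.}
\end{equation}

In particular, bodies can be moved apart, and $K_n$ is the group completion of the monoid of equivalence classes. We next show that nothing is lost in this completion, using Zylev's argument for polyhedra~\cite{Sah}. If $X$ and $Y$ are bounded bodies with $\vol X<\vol Y$, then in a fine enough grid there are fewer cubes meeting $X$ than cubes inside $Y$. So $X$ is equivalent to a subset of $Y$.

Suppose that $[A]=[B]$, so that there is an equivalence $\varphi\colon A\sqcup C\to B\sqcup C$ with all three bodies bounded. We may assume that $\vol A>0$. By cutting $C$ into small pieces and cancelling them one at a time, we may also assume that $2\vol C<\vol A$. Put $X=A\sqcup C$ and $C_1=\varphi^{-1}(C)$. The set $X\setminus(C\cup C_1)$ has larger volume than $C$, so it contains a body $C_2\sim C$. Exchanging $C_2$ first with $C_1$ and then with $C$ gives
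\[
B\sim X\setminus C_1\sim X\setminus C_2\sim X\setminus C=A .
\]
We have proved the following.

\begin{Proposition}\label{Pcancel}
Two bodies in $\R^n$ are equivalent if and only if they have the same class in $K_n$.
\end{Proposition}

We shall also need a formal version of Green's formula. Let $\Delta$ be an oriented $n$-simplex, let $g=(g_0,\dots,g_d)\colon\Delta\to\R^n$ be of class $C^1$, and put
\[
\eta_g=g_0\,\dd g_1\wedge\dots\wedge\dd g_d .
\]
We claim that for any adapted partition
\begin{equation}\label{Egreen}
[\p\Delta,\eta_g]=\sum_i\varepsilon_i\,\lambda\bigl(g(U_i)\bigr)\qquad\text{in }\F_d .
\end{equation}
The right-hand side is $[\R^d,\rho']$ with $\rho'=\sum\varepsilon_i\ell_{g(U_i)}$. On each facet of $\Delta$ take a partition adapted to $\bar g=(g_1,\dots,g_d)$. Rules (R1) and (R2) then turn the left-hand side into $[\R^d,\rho]$, where $\rho(x)$ is the signed sum of the values of $g_0$ over the points of $\p\Delta\cap\bar g^{-1}(x)$. For every smooth function $\psi$ on $\R^d$, the ordinary theorem of Stokes gives
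\[
\int\psi\rho=\int_{\p\Delta}(\psi\circ\bar g)\,\eta_g=\int_\Delta(\psi\circ\bar g)\,\dd g_0\wedge\dots\wedge\dd g_d=\int\psi\rho' .
\]
So $\rho=\rho'$ outside a negligible set, and this proves~\eqref{Egreen}.

Call a form on $\Delta$ \emph{elementary} if it is $\eta_g-\eta_{g'}$, where $g$ and $g'$ are $C^1$ maps with the same Jacobian. Take a partition adapted to both maps. Where the Jacobian is nonzero, $g'\circ g^{-1}$ is a volume-preserving map from $g(U_i)$ to $g'(U_i)$. Formulae~\eqref{Eml} and~\eqref{Egreen} now give the next result.

\begin{Proposition}\label{Pelem}
If $\eta$ is an elementary form on $\Delta$, then $\mu[\p\Delta,\eta]=0$ in $K_n$.
\end{Proposition}

\section{A homotopy operator without integration}

Take affine coordinates $u^1,\dots,u^n$ on $\Delta$, and write $s=u^1$ and $\p_i=\p/\p u^i$. Put
\[
\omega_0=\dd u^1\wedge\dots\wedge\dd u^n,\qquad\omega_i=i_{\p_i}\omega_0,\qquad\omega_{ij}=i_{\p_j}\omega_i .
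\]
A closed $d$-form $\sum f^i\omega_i$ with only two nonzero terms is elementary. In general there are $n$ terms, and we should like to write the form as a sum of closed forms with two terms each. The familiar way to do this, due to Feng and Shang~\cite{FS}, integrates the functions $\p_if^i$, and so is not available here.

We use instead a frame which is generated by two of its members. Let $c_r=s^r/r!$, and put
\[
X_1=\p_1,\qquad X_a=\sum_{b=a}^nc_{b-a}\,\p_b\quad(2\le a\le n),
\]
so that $[X_1,X_a]=X_{a+1}$ for $2\le a<n$. The forms $\theta_a=i_{X_a}\omega_0$ are a basis for the $d$-forms, and the change of basis from the $\omega_i$ is polynomial in both directions. We have $\theta_1=\omega_1$, and
\begin{equation}\label{Etheta}
\theta_2=-\dd s\wedge\dd(u^3-c_1u^2)\wedge\dots\wedge\dd(u^n-c_{n-2}u^2).
\end{equation}
To see this, note that the functions $s$, $u^2$ and $u^b-c_{b-2}u^2$ $(b\ge3)$ are coordinates with Jacobian one, in which $X_2$ is the second coordinate field.

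For $2\le a<n$ put $\kappa_a=\sum_{b\ge a}c_{b-a}\,\omega_{b1}$. From
\begin{equation}\label{Eplanar}
\dd(f\omega_{b1})=(\p_1f)\,\omega_b-(\p_bf)\,\omega_1
\end{equation}
we obtain
\[
\dd(f\kappa_a)=f\,\theta_{a+1}+(\p_1f)\,\theta_a-(X_af)\,\theta_1 .
\]
The first term contains no derivative of $f$, so it can be inverted algebraically. Define
\[
P\Bigl(\sum_{a=1}^nf^a\theta_a\Bigr)=\sum_{a=3}^nf^a\kappa_{a-1},\qquad Q=\id-\dd P .
\]
Then $Q$ fixes $f\theta_1$ and $f\theta_2$, whereas for $a\ge3$
\[
Q(f\theta_a)=-(\p_1f)\,\theta_{a-1}+(X_{a-1}f)\,\theta_1 .
\]
Each application of $Q$ moves the unwanted part of the form down by one place, so $Q^{n-2}\eta$ involves only $\theta_1$ and $\theta_2$. As $\dd PQ^r=Q^r-Q^{r+1}$, the finite series
\[
H=\sum_{r=0}^{n-3}P(\id-\dd P)^r
\]
satisfies
\begin{equation}\label{Ehom}
\eta=\dd H\eta+Q^{n-2}\eta .
\end{equation}

The iteration resembles that of~\cite{Sau}, although the operators used there act on contact forms on a jet bundle. The operator $P$ is a case of the algebraic inverse in Rumin's construction for Carnot groups~\cite{Rum}, and is related to Gromov's inversion of underdetermined operators~\cite[Section~2.3.8]{Gro}.

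Suppose now that $\eta$ is semialgebraic, closed and of class $C^{n-1}$. The operator $Q$ has order one and $P$ has order zero, both with polynomial coefficients. So $H\eta$ is semialgebraic of class $C^2$, and $Q^{n-2}\eta$ is semialgebraic of class $C^1$. The latter form is closed by~\eqref{Ehom}. It equals $f^1\theta_1+f^2\theta_2$ for some functions $f^1$ and $f^2$, and so it is elementary by~\eqref{Etheta}. Also $H\eta=\sum_{b=2}^nh_b\,\omega_{b1}$ for some functions $h_b$, and each $\dd(h_b\omega_{b1})$ is elementary by~\eqref{Eplanar}. This gives the decomposition we need.

\begin{Proposition}\label{Psplit}
A closed semialgebraic $d$-form of class $C^d$ on a $(d+1)$-simplex is a sum of at most $d+1$ elementary forms.
\end{Proposition}

The case $n=3$ is written out in Appendix~\ref{App}.

\section{A complete invariant}

Propositions~\ref{Pelem} and~\ref{Psplit} show that $\mu$ respects rule (C), so that it induces a homomorphism $\Pc_d\to K_n$. To obtain an inverse we must show that $\lambda(A)=\lambda(B)$ in $\Pc_d$ whenever $A\sim B$.

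By~\eqref{Ebdd} we may take $A$ and $B$ to be bounded. As $\lambda$ is additive, we may take them to be open and connected, and related by a diffeomorphism $\varphi$ with constant Jacobian. The reflection $t\mapsto-t$ does not alter $\lambda$, so we may suppose that this Jacobian is $1$.

The closure of the graph of $\varphi$ is compact. Choose a triangulation $h=(g,g')$ of it, of class $C^n$ and compatible with the graph, where $g$ and $g'$ are the two components in $\R^n\times\R^n$. The frontier of the graph has dimension less than $n$. So on the interior $U$ of each $n$-simplex $\Delta$ the map $g$ is an embedding into $A$, and $g'=\varphi\circ g$. Orient $\Delta$ so that $g$ has positive Jacobian. The form $\eta_g-\eta_{g'}$ is closed and of class $C^d$, and so~\eqref{Egreen} and (C) give
\[
\lambda\bigl(g(U)\bigr)-\lambda\bigl(g'(U)\bigr)=[\p\Delta,\eta_g-\eta_{g'}]=0\qquad\text{in }\Pc_d .
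\]
Up to negligible sets, the $g(U)$ partition $A$ and the $g'(U)$ partition $B$. Summing over $\Delta$ gives $\lambda(A)=\lambda(B)$.

Thus $\lambda$ induces a homomorphism $K_n\to\Pc_d$, and it is inverse to $\mu$ by~\eqref{Eml} and the sentence following it. Every element of $K_n$ is a difference of two bodies, and with Proposition~\ref{Pcancel} we arrive at our main result.

\begin{Theorem}\label{Tmain}
For every $n\ge2$, the maps $\mu$ and $\lambda$ are inverse isomorphisms between $\Pc_{n-1}$ and $K_n$. Two bodies $A,B\subset\R^n$ are equivalent if and only if $\lambda(A)=\lambda(B)$ in $\Pc_{n-1}$. In particular, volume is a complete invariant of bodies in $\R^n$ if and only if the value map $\Pc_{n-1}\to\R$ is injective.
\end{Theorem}

Rule (C) is stated only for simplices, but it permits any deformation of a contour. Let $M$ be a Nash submanifold of a Euclidean space, and let $\eta$ be a closed Nash $d$-form on $M$, extended to a neighbourhood by a Nash retraction. A continuous semialgebraic simplex $\sigma\colon\tau\to M$ of dimension $d$ defines a symbol $[\sigma,\eta]=[\tau,\sigma^*\eta]$. The pullback exists outside a negligible set, and is integrable because $\sigma$ is bounded.

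Now let $\sigma\colon\Delta\to M$ be a continuous semialgebraic simplex of dimension $n$. Choose a triangulation $h$ of $\Delta$, compatible with its faces, such that $h$ and $\sigma\circ h$ are of class $C^n$. Orient the $n$-simplices by $h$, apply (C) to $(\sigma\circ h)^*\eta$ on each of them, and add. The interior facets cancel in pairs. On the remaining facets $h$ is a change of variables, so their sum is $[\p\sigma,\eta]$ by (R1) and (R2). Hence $[\p\sigma,\eta]=0$ in $\Pc_d$. As semialgebraic chains compute the homology of $M$, we obtain the following.

\begin{Proposition}\label{Phom}
Let $\eta$ be a closed Nash $d$-form on a Nash manifold $M$ of any dimension. If a semialgebraic $d$-cycle $c$ is homologous to zero in $M$, then $[c,\eta]=0$ in $\Pc_d$, and hence $\mu[c,\eta]=0$ in $K_{d+1}$.
\end{Proposition}

So deforming a $d$-dimensional contour, for instance in a smooth complex variety, always corresponds to a dissection in $\R^{d+1}$, however large the dimension of the variety.

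\section{Changing the dimension}\label{Sflat}

Define $\fl\colon\F_d\to\F_{d+1}$ by $\fl[D,\rho]=[I\times D,\rho]$, and $\fl\colon K_n\to K_{n+1}$ by $\fl[A]=[I\times A]$. These maps commute with $\mu$. We claim that, in the notation of (R3),
\begin{equation}\label{ENL}
[C,\p_tF]=\fl[D,F_b-F_a]\qquad\text{in }\F_{d+1}.
\end{equation}
Decompose $C$ cylindrically so that on each open cell $F$ is Nash and $\p_tF$ has constant sign. As $F$ is continuous in $t$, the right-hand sides for the cells in one cylinder telescope, and it is enough to treat a single cell. If $\p_tF=0$ there, both sides vanish. Otherwise, after removing a negligible subset of $D$, the map
\[
(t,x)\longmapsto\Bigl(\frac{F-F_a}{F_b-F_a},\,x\Bigr)
\]
is a diffeomorphism onto $I\times D$ with positive Jacobian $\p_tF/(F_b-F_a)$. Then~\eqref{ENL} is an instance of (R2).

One consequence is that $[A,1]=\fl\lambda(A)$ for every body $A$. With~\eqref{Egreen} and (R2), this gives $[\Delta,\dd\eta_g]=\fl[\p\Delta,\eta_g]$, and so Stokes' formula on a simplex is indeed contained in the three rules.

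Another consequence is that a derivation by (R1)--(R3), involving at most $N$ variables, gives an equality in $\F_N$ when each symbol is multiplied by a unit cube of the appropriate dimension. If the derivation identifies $[A,1]$ with $[B,1]$, where $A,B\subset\R^n$, we may apply $\mu$ and Proposition~\ref{Pcancel} to obtain $I^{N+1-n}\times A\sim I^{N+1-n}\times B$. Conversely, an equivalence $I^r\times A\sim I^r\times B$ gives a derivation, by (R2) and (R3).

Finally, any combination of symbols can be brought by (R3) into some $\F_d$. There it equals $\lambda(A)-\lambda(B)$ for two bodies $A$ and $B$, and after one more application of $\fl$ it becomes $[A,1]-[B,1]$. This proves the following result.

\begin{Theorem}\label{Tstable}
An equality $\vol A=\vol B$ can be derived from the rules of Kontsevich and Zagier if and only if $I^r\times A\sim I^r\times B$ for some $r$. The Kontsevich--Zagier conjecture is therefore equivalent to the statement that any two bodies of equal volume become equivalent after multiplication by a unit cube.
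\end{Theorem}

This argument realizes rule (C) by a dissection only in $\R^{n+1}$. It is the homotopy operator which allows Theorem~\ref{Tmain} to stay in $\R^n$.

\section{Plane regions and quadrics}

We now show that the value map on $\Pc_1$ is injective. The passage from curves to commutative groups is the one used by Huber and W\"ustholz~\cite{HW}, and it rests on two published results.

The first is due to Rosenlicht~\cite[Chapter~V]{Ser}. Let $\alpha$ be a rational differential on a smooth projective curve over $\Qb$. Then there are a connected commutative algebraic group $J$ (a generalized Jacobian), an invariant $1$-form $\hat\alpha$ on $J$, and a morphism $\iota$ to $J$ from the complement of the poles of $\alpha$, all defined over $\Qb$, such that $\iota^*\hat\alpha=\alpha$.

The second is W\"ustholz's analytic subgroup theorem~\cite{Wus}; see also~\cite[Chapter~6]{HW}. Let $G$ be a connected commutative algebraic group over $\Qb$, and let $\beta$ be an invariant $1$-form defined over $\Qb$. Suppose that $w\in\Lie G(\C)$ satisfies $\exp w\in G(\Qb)$ and $\beta(w)=0$. Then there is a connected algebraic subgroup $G'$, defined over $\Qb$, such that $w\in\Lie G'(\C)$ and $\beta$ vanishes on $G'$.

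Take $e\in\Pc_1$ with value zero. By (R1) we may write $e=\sum_{i=1}^r[D_i,\rho_i]$, where each $D_i$ is an open interval, $\rho_i$ is Nash on $D_i$, and the graph of $\rho_i$ avoids the singular points of its Zariski closure. Let $C_i$ be the smooth projective model of that closure, and let $\alpha_i=\rho_i\,\dd x$, regarded as a rational differential on $C_i$.

The graph lifts to $C_i(\C)$. After a change of parameter it extends to a continuous semialgebraic path $\gamma_i\colon[0,1]\to C_i(\C)$ with algebraic endpoints. The form $\alpha_i$ is regular along the interior of this path. It is also regular at the endpoints, because a pole there would contradict absolute integrability.

Choose $J_i$, $\hat\alpha_i$ and $\iota_i$ as above, and put $G=\prod J_i$ and $\beta=\sum\hat\alpha_i$. Let $p_i$ and $q_i$ be the initial and final points of $\iota_i\circ\gamma_i$. The paths
\[
\Gamma_i=(q_1-p_1,\dots,q_{i-1}-p_{i-1},\ \iota_i\circ\gamma_i-p_i,\ 0,\dots,0)
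\]
join up to give a semialgebraic path $\Gamma$ in $G(\C)$ from the origin to an algebraic point $q$. By invariance $\Gamma_i^*\beta=\gamma_i^*\alpha_i$, and this form is real. Therefore
\[
e=[\Gamma,\re\beta],\qquad\int_\Gamma\beta=0 .
\]

The exponential map is the universal covering of $G(\C)$. Lift $\Gamma$ to a path starting at zero, and let $w$ be its endpoint. Then $\exp w=q$ and $\beta(w)=\int_\Gamma\beta=0$, so the analytic subgroup theorem provides a subgroup $G'$. The path $t\mapsto\exp(tw)$ lies in $G'(\C)$, and is homotopic to $\Gamma$ in $G(\C)$ with its endpoints fixed.

The groups $G'(\C)$ and $G(\C)$ are Nash manifolds over $\A$. Join the origin to $q$ by a semialgebraic path in $G'(\C)$, and add a semialgebraic cycle, to obtain a chain $\Gamma'$ in $G'(\C)$ homologous to $t\mapsto\exp(tw)$. The cycle $\Gamma-\Gamma'$ is then homologous to zero in $G(\C)$. Invariant forms on a commutative group are closed, so Proposition~\ref{Phom} gives
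\[
e=[\Gamma,\re\beta]=[\Gamma',\re\beta]=0,
\]
the last equality holding because $\beta$ vanishes on $G'$. Theorem~\ref{Tmain} now solves the problem in the plane.

\begin{Theorem}\label{Tplane}
Two semialgebraic subsets of the plane, with algebraic coefficients and finite area, are equivalent if and only if their areas are equal. In particular, such a set of positive area can be dissected into a square with algebraic vertices if and only if its area is algebraic.
\end{Theorem}

It follows that volume is injective on the image of $K_2$ in every $K_n$. To apply this, let $A\subset\R^3$ be a bounded body whose frontier lies in a finite union of planes and quadrics. After a unimodular linear change of coordinates we may suppose that each of their equations is monic in $t$. On the cells of a decomposition of $\R^2$, the function $\ell_A$ is then an integer combination of functions $l\pm\sqrt q$, where $l$ is affine and $q$ has degree at most two. We must therefore consider symbols $[D,l]$ and $[D,\sqrt q]$ with $D$ bounded.

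The function $l$ has a polynomial primitive in either variable. After an affine change of variables, there are two possibilities for $q$. It may have degree at most one in $x^2$, and then $\sqrt q$ has a semialgebraic primitive in $x^2$. Otherwise $q=r+c$, where $r=\pm(x^1)^2\pm(x^2)^2$ and $c$ is constant. In that case we use $r$ and $m=x^2/x^1$ as coordinates on each piece of an adapted partition. The integrand becomes
\[
\frac{\sqrt{r+c}}{2\,|1\pm m^2|},
\]
which has a semialgebraic primitive in $r$.

In every case~\eqref{ENL} shows that the symbol lies in $\fl\F_1$. So $[A]=\mu\lambda(A)$ lies in $\fl K_2$, and Proposition~\ref{Pcancel} gives our last result.

\begin{Theorem}\label{Tquadric}
Two bounded solids in $\R^3$, whose frontiers lie in finite unions of planes and quadrics with algebraic coefficients, are equivalent if and only if their volumes are equal.
\end{Theorem}

\section{Discussion}

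The two parts of the paper have different ingredients. Theorem~\ref{Tmain} uses no transcendence theory, and its proof works over any real closed subfield of $\R$. Its essential step is Proposition~\ref{Psplit}, where the homotopy operator is needed for $n\ge3$; in the plane a closed $1$-form is already elementary. Theorem~\ref{Tplane}, by contrast, depends on the coefficients being algebraic. The unit disc is not equivalent to the rectangle $I\times(0,\pi)$, even if maps with arbitrary real coefficients are allowed. For the numbers $c$ such that the disc is equivalent to $I\times(0,c)$, by a map of a given complexity, form a semialgebraic set defined over $\mathbb{Q}$. That set cannot be $\{\pi\}$.

For general bodies in $\R^3$, Theorem~\ref{Tmain} identifies the remaining question with the injectivity of the value map on $\Pc_2$. This concerns all linear relations between double integrals of algebraic functions, and nothing here proves it. I also do not know whether $\fl\colon K_n\to K_{n+1}$ is injective when $n\ge3$. If it always is, then the Kontsevich--Zagier conjecture is equivalent to a positive answer to the dissection problem in every fixed dimension.

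Our equivalences are usually discontinuous along the cuts. It would be interesting to know whether two semialgebraic discs of equal area are always related by an area-preserving semialgebraic homeomorphism.

\appendix
\section{The calculation in three dimensions}\label{App}

Take coordinates $(s,u,v)$, and let subscripts on functions denote derivatives. Consider the closed form
\[
\eta=a\,\dd u\wedge\dd v-b\,\dd s\wedge\dd v+c\,\dd s\wedge\dd u,\qquad a_s+b_u+c_v=0 .
\]
With $f=c-sb$ we have $\eta=a\theta_1+b\theta_2+f\theta_3$ and $H\eta=f\omega_{21}+sf\omega_{31}$. Formula~\eqref{Ehom} writes $\eta$ as the sum of the three forms
\begin{gather*}
(a+f_u+sf_v)\,\dd u\wedge\dd v-(b-f_s)\,\dd s\wedge\dd(v-su),\\
-f_s\,\dd s\wedge\dd v-f_u\,\dd u\wedge\dd v,\\
(sf)_s\,\dd s\wedge\dd u-sf_v\,\dd u\wedge\dd v .
\end{gather*}
The corresponding pairs of maps are
\begin{align*}
g&=(a+f_u+sf_v,\ u,\ v), & g'&=(b-f_s,\ s,\ v-su),\\
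g&=(-f_s,\ s,\ v), & g'&=(f_u,\ u,\ v),\\
g&=((sf)_s,\ s,\ u), & g'&=(sf_v,\ u,\ v).
\end{align*}
In the second pair both Jacobians are $f_{su}$, and in the third both are $(sf)_{sv}$. In the first pair they are
\[
a_s+f_v+f_{su}+sf_{sv}\qquad\text{and}\qquad-b_u-sb_v+f_{su}+sf_{sv},
\]
and their difference is $a_s+b_u+c_v=0$. The three correspondences $g'\circ g^{-1}$ therefore preserve volume, and they have been obtained from $\eta$ without any integration.

\begin{thebibliography}{99}
\small
\bibitem{Ayo} Ayoub J., Une version relative de la conjecture des p\'eriodes de Kontsevich--Zagier, \emph{Ann. of Math.} \textbf{181} (2015), 905--992.
\bibitem{BB} Belkale P., Brosnan P., Periods and Igusa local zeta functions, \emph{Int. Math. Res. Not.} \textbf{2003} (2003), 2655--2670.
\bibitem{BCR} Bochnak J., Coste M., Roy M.-F., \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{CV} Cresson J., Viu-Sos J., On the equality of periods of Kontsevich--Zagier, \emph{J. Th\'eor. Nombres Bordeaux} \textbf{34} (2022).
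\bibitem{DK} Delfs H., Knebusch M., On the homology of algebraic varieties over real closed fields, \emph{J. Reine Angew. Math.} \textbf{335} (1982), 122--163.
\bibitem{EW} Edmundo M.J., Woerheide A., Comparison theorems for o-minimal singular (co)homology, \emph{Trans. Amer. Math. Soc.} \textbf{360} (2008).
\bibitem{FS} Feng K., Shang Z., Volume-preserving algorithms for source-free dynamical systems, \emph{Numer. Math.} \textbf{71} (1995), 451--463.
\bibitem{Gro} Gromov M., \emph{Partial differential relations}, Springer, 1986.
\bibitem{HP} Henriques A., Pak I., Volume-preserving PL-maps between polyhedra, preprint, 2004.
\bibitem{HW} Huber A., W\"ustholz G., \emph{Transcendence and linear relations of 1-periods}, Cambridge University Press, 2022.
\bibitem{KZ} Kontsevich M., Zagier D., Periods, in \emph{Mathematics unlimited: 2001 and beyond}, Springer, 2001, 771--808.
\bibitem{Mos} Moser J., On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} \textbf{120} (1965), 286--294.
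\bibitem{Paw} Paw{\l}ucki W., Strict $C^p$-triangulations: a new approach to desingularization, \emph{J. Eur. Math. Soc.} \textbf{26} (2024).
\bibitem{Rum} Rumin M., Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups, \emph{C. R. Acad. Sci. Paris S\'er. I} \textbf{329} (1999), 985--990.
\bibitem{Sah} Sah C.-H., \emph{Hilbert's third problem: scissors congruence}, Pitman, 1979.
\bibitem{Sau} Saunders D., Lepage equivalents and the variational bicomplex, \emph{SIGMA} \textbf{20} (2024), 013, arXiv:2309.01594.
\bibitem{Ser} Serre J.-P., \emph{Algebraic groups and class fields}, Springer, 1988.
\bibitem{Viu} Viu-Sos J., A semi-canonical reduction for periods of Kontsevich--Zagier, \emph{Int. J. Number Theory} \textbf{17} (2021), 147--174.
\bibitem{Wus} W\"ustholz G., Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen, \emph{Ann. of Math.} \textbf{129} (1989), 501--517.
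\end{thebibliography}

\end{document}
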